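\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{codim_question}{Codimension Question}
\newtheorem*{gap_theorem}{Dimension Gap Theorem~\ref{theorem:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\h{\mathfrak h}
\def\Car{\textnormal{Car}}
\def\diam{\textnormal{diam}}
\def\CAT{\textnormal{CAT}}

\begin{document}

\title{Hyperbolic groups can skip dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$ there is a hyperbolic group of dimension $n$ whose subgroups of infinite index all have homological dimension at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

The following question of Gromov is part of Question~1.7 in Bestvina's list \cite{Bestvina}.

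\begin{codim_question}
Given $n$ and $r\le n-2$, is there a hyperbolic group of dimension $n$ with no (quasiconvex) subgroups of codimension at most $r$?
\end{codim_question}

We take a subgroup of codimension at most $r$ to be one of infinite index and dimension at least $n-r$. The extreme case $r=n-2$ asks for all subgroups of infinite index to be free. For $n\ge 3$ such a group would be a one-ended hyperbolic group with no surface subgroup, and we do not decide whether one exists. We give a positive answer in every other case.

\begin{gap_theorem}
For every $n\ge 3$ there is a torsion-free hyperbolic group of homological and cohomological dimension $n$ in which every subgroup of infinite index has homological dimension at most $2$.
\end{gap_theorem}

Homological and cohomological dimension agree for groups of type $FP$, and differ by at most $1$ for countable groups (\cite{Bieri}, Thm.~4.6). So a quasiconvex subgroup of infinite index has cohomological dimension at most $2$, and an arbitrary one has cohomological dimension at most $3$.

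The closest earlier results concern rank one lattices. Using Corlette's gap for the critical exponent \cite{Corlette}, Connell--Farb--McReynolds \cite{CFM} show that a finitely generated torsion-free discrete subgroup of $\mathrm{Sp}(m,1)$ without parabolics has homological dimension $4m$ or at most $4m-2$. In $\mathrm{F}_4^{-20}$ the alternatives are $16$ or at most $12$. This gives $r=1$ in dimensions $4m\ge 8$, and $r=3$ in dimension $16$. In the other direction, Wilton \cite{Wilton} rules out $r=n-2$ for cubulated hyperbolic groups of dimension $n\ge 3$. Fournier-Facio--Sun \cite{FFS} construct finitely generated groups of every dimension $n\ge 3$ whose proper subgroups are cyclic. Their groups are not finitely presented, and they raise the problem of finding gaps in hyperbolic groups.

\medskip

As in \cite{CFM}, the idea is that a subgroup of high dimension must be large, and that a large subgroup must have finite index. There are three steps.
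\begin{enumerate}
\item We build a hyperbolic group $G$ of dimension $n$ from a tower of complexes, each of which is the vertex link of the next. Each is a random finite cover, chosen so that its small subsets carry no efficient $2$-cycles (\S~\ref{section:tower}--\ref{section:covers}).
\item We show that a nonzero class in the third homology of a subgroup of $G$ forces a dense subgraph in a cover of one of finitely many \emph{test graphs} (\S~\ref{section:cycles}).
\item We add random relators, preserving asphericity, so that no subgroup of infinite index gives rise to such a dense subgraph (\S~\ref{section:quotient}).
\end{enumerate}

Two comments are in order.

First, one notion of size would not be enough. The group $G$ has subgroups of every dimension, and those of high dimension may grow very slowly compared with $G$. Each is large only when measured against a suitable test graph. It matters that finitely many tests suffice.

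Second, several ingredients are borrowed. The tower is Osajda's construction \cite{Osajda} of high-dimensional hyperbolic Coxeter groups, the first of which are due to Januszkiewicz--\'Swi\k{a}tkowski \cite{JS}. We describe it in the language of Danzer's power complexes \cite{Danzer}. Section~\ref{section:covers} combines the sparseness of random lifts \cite{Amit_Linial}, random partitions in the style of \cite{KPR}, and a deformation in the style of Federer--Fleming \cite{Federer_Fleming}. Section~\ref{section:quotient} adapts Gromov's randomly labeled expanders \cite{Gromov} and Silberman's proof of their spectral gap \cite{Silberman}.

\section{Background}

\subsection{Davis complexes}

Let $L$ be a finite flag complex with no induced $4$-cycle, whose vertices are properly colored with at most $k$ colors. Let $W$ be its right-angled Coxeter group and $\Sigma$ its Davis complex \cite{Davis}. This is a $\CAT(0)$ cube complex of dimension at most $k$. Its vertex set is $W$, and its cubes are the cosets $wW_F$, where $F$ is a simplex of $L$ or is empty. By Moussong's theorem, $W$ is hyperbolic.

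We identify cubes with their vertex sets and use the edge path metric, which counts separating walls. Each wall is labeled by a vertex of $L$, and so has a color. Crossing walls have adjacent labels, so walls of one color are disjoint.

\begin{lemma}[Thin hulls]\label{lemma:hull}
There do not exist two disjoint walls which both cross two other disjoint walls. The convex hull of a set of $s$ vertices with diameter $D$ has at most $C(s,k)(D+1)$ cubes.
\end{lemma}
\begin{proof}
Suppose that $a_1,a_2$ are disjoint, that $b_1,b_2$ are disjoint, and that each $a_i$ crosses each $b_j$. A wall separating $a_1$ from $a_2$ crosses both $b_j$. So we may assume that no wall separates either pair. The four carriers then meet pairwise, and share a vertex by Helly's property. The link of this vertex has an induced $4$-cycle, which is a contradiction.

Join one of the $s$ vertices, $o$, to the others by geodesics. Sorting the walls of the hull by geodesic and by color divides them into at most $sk$ chains of disjoint walls, each of length at most $D$. Let $A,B$ be subsets of two chains. A wall of $A$ crosses an interval of $B$, and two consecutive walls of $B$ are both crossed by at most one wall of $A$. So there are at most $|A|+|B|$ crossing pairs.

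Hence all subgraphs of the crossing graph have bounded average degree, and the crossing graph has $O(D+1)$ cliques. A vertex of the hull is determined by the clique of adjacent walls which separate it from $o$. Each cube is determined by its vertex farthest from $o$ and a subset of that clique.
\end{proof}

\subsection{Small cancellation}

We use the following case of the very small cancellation theorem of Gromov and Delzant--Gromov \cite{Delzant_Gromov}, together with Coulon's asphericity theorem. These are the two general theorems stated in the introduction of \cite{Coulon}. Their convexity and local contractibility hypotheses hold for convex subcomplexes in the $\CAT(0)$ metric. The dependence on $k$ comes only from comparing that metric with ours.

\begin{theorem}[Coulon, \cite{Coulon}]\label{theorem:Coulon}
For every $k$ there is $\lambda_0>0$ as follows. Let $G$ act freely and cocompactly on a hyperbolic $\CAT(0)$ cube complex $\Sigma$ of dimension at most $k$. Then there are $\kappa_0,T_0$ such that the following holds for all $T\ge T_0$. Let $R_1,\dots,R_s$ be nontrivial subgroups acting cocompactly on convex subcomplexes $Y_1,\dots,Y_s$. Suppose that
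\begin{enumerate}
\item every nontrivial element of an $R_i$ moves every vertex at least $T$; and
\item the $\kappa_0$-neighborhoods of $Y_i$ and $gY_j$ meet in a set of diameter at most $\lambda_0T$, unless $i=j$ and $g\in R_i$.
\end{enumerate}
Then $\bar G=G/\langle\!\langle R_1,\dots,R_s\rangle\!\rangle$ is hyperbolic, and attaching cones to $G\backslash\Sigma$ along the $R_i\backslash Y_i$ gives a $K(\bar G,1)$.
\end{theorem}

\section{A tower of complexes}\label{section:tower}

Fix $n\ge 3$. Put $k_1=2$, $k_{m+1}=2^{k_m}$ and $k=k_n$. Until \S~\ref{section:quotient}, the letter $C$ denotes various constants depending only on $n$.

\subsection{The construction}

We define $K_1,\dots,K_n$ inductively. Each $K_m$ is a family of nonempty subsets of a finite vertex set, called \emph{faces}, which contains the singletons and is closed under nonempty intersections. The subsets of faces form a flag complex $L_m$ with no induced $4$-cycle, properly colored with at most $k_m$ colors. In particular, faces have at most $k$ vertices.

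Let $K_1$ consist of the vertices and edges of a hexagon. Given $K_m$, let $W_m$ and $\Sigma_m$ be the Coxeter group and Davis complex of $L_m$, and put
$$\tilde K_{m+1}=\{wW_F : w\in W_m,\ F\in K_m\cup\{\emptyset\}\}.$$
These faces are cubes of $\Sigma_m$, and every cube lies in a face. Choose a finite index subgroup $G_m$ of the kernel of the map $W_m\to(\Z/2)^{k_m}$ which counts colors. This kernel is torsion-free. Put $K_{m+1}=G_m\backslash\tilde K_{m+1}$. The \emph{girth} of $K_{m+1}$ is the least distance that a nontrivial element of $G_m$ moves a vertex. It will always exceed $10k$.

We check that the induction continues. The map to $(\Z/2)^{k_m}$ gives a proper coloring. The other conditions are local, so they can be checked in $\Sigma_m$. If some vertices lie pairwise in cubes, then the walls separating them cross pairwise, so the vertices all lie in one cube. Thus $L_{m+1}$ is flag. If $x_1,x_2,x_3,x_4$ is an induced $4$-cycle, then two disjoint walls separate $x_1$ from $x_3$, and two more separate $x_2$ from $x_4$. Each of these four walls cuts off one $x_i$ from the other three. Consecutive ones therefore cross, contrary to Lemma~\ref{lemma:hull}.

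Vertices have rank $0$, the edges of $K_1$ have rank $1$, and the rank of $wW_F$ is one more than that of $F$. The \emph{level} of a face of $K_m$ is $m$ minus its rank. Faces of level $0$ are \emph{facets}.

The \emph{folding map} $wW_F\mapsto F$ takes faces of $K_m$ other than vertices to faces of $K_{m-1}$, preserving levels and inclusions. For $2\le j\le m$, iterating it gives a map
$$\phi_j:\{\text{faces of $K_m$ of level less than } j\}\to K_{j-1}.$$
If $\tau$ has level $j$, then $\phi_j$ restricts to a poset isomorphism from the faces strictly containing $\tau$ to $K_{j-1}$. We call this poset the \emph{link} of $\tau$. All of this applies equally to covers of $K_m$.

\subsection{Carriers}

Write $|K|$ for the order complex of $K$; its simplices are chains of faces. The \emph{closure} of a cube is the smallest face containing it. For a finite nonempty set $Z$ of vertices of $\Sigma_m$, let $\Car(Z)\subset|\tilde K_{m+1}|$ be spanned by the closures of the cubes in the convex hull of $Z$.

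\begin{lemma}[Carriers]\label{lemma:carrier}
The complex $\Car(Z)$ is contractible, increases with $Z$, and contains every chain of faces lying in $Z$. It has at most $C(|Z|,k)(\diam Z+1)$ simplices.
\end{lemma}
\begin{proof}
Taking the closure, and intersecting with the hull, are order-preserving maps between the cubes of the hull and their closures. One composite is the identity and the other is increasing. So $\Car(Z)$ is homotopy equivalent to the hull. The count follows from Lemma~\ref{lemma:hull}, since a face has at most $2^k$ subfaces.
\end{proof}

Put $G=G_{n-1}$, $\Sigma=\Sigma_{n-1}$ and $X=|K_n|$. By the lemma, $X$ is a finite $n$-dimensional $K(G,1)$. Every $(n-1)$-simplex of $X$ lies in exactly two $n$-simplices. Indeed, if it omits rank $0$, this holds because a face of rank $1$ has two vertices. Otherwise it follows by induction in the link of a vertex. Hence
\begin{equation}\label{equation:top}
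H_n(G;\Z/2)\ne 0.
\end{equation}

\subsection{Arcs}

\begin{definition}
Let $2\le j\le m$. A \emph{$j$-path} of length $r$ in $K_m$, or in a cover, is a sequence of facets $f_0,\dots,f_r$ in which consecutive facets share a face of level less than $j$. A \emph{$j$-arc} is a $j$-path together with distinct faces $\tau\subset f_0$ and $\tau'\subset f_r$ of level $j$. It is \emph{transverse} if $\tau\cap\tau'=\emptyset$.

Two facets $f,f'$ containing a face of level $j$ are \emph{$r$-close} if $\phi_j(f)$ and $\phi_j(f')$ are joined by at most $2r+2$ steps between intersecting facets of $K_{j-1}$.
\end{definition}

\begin{lemma}[Separation]\label{lemma:separation}
Suppose that $K_j,\dots,K_{m-1}$ have girth greater than $k(2r+3)$. Let $\tau\in\tilde K_m$ have level $j$. Let $\gamma,\gamma'$ be $j$-paths of length at most $r$ starting at facets $f,f'\supset\tau$. Let $\h,\h'$ be half-spaces disjoint from $\tau$, which meet facets of $\gamma,\gamma'$ respectively. If $\h\cap\h'\ne\emptyset$, then $f$ and $f'$ are $r$-close.
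\end{lemma}
\begin{proof}
Enlarge $\h,\h'$ to maximal half-spaces disjoint from $\tau$. Their walls are then dual to edges leaving $\tau$. So their labels $t,t'$ do not lie in the folded face $F$ of $\tau$. The two walls are equal or cross, so $t,t'$ lie in a common facet of $K_{m-1}$.

Some facet of $\gamma$ is crossed by the wall of $\h$, and the fold of that facet contains $t$. So after truncation, $\gamma$ and $\gamma'$ fold to paths in $K_{m-1}$ ending at facets which contain $t$ and $t'$. If $m=j$ this proves the lemma.

Otherwise $F$ is a face of level $j$, and we lift the folded paths to $\tilde K_{m-1}$, starting at one lift $\tilde F$. By the girth hypothesis, the resulting lifts $\tilde t,\tilde t'$ lie in a common cube. Neither lies in $\tilde F$, so there are half-spaces disjoint from $\tilde F$ containing $\tilde t$ and $\tilde t'$ respectively. These half-spaces intersect: if neither contains both points, then both walls cross the cube, and so cross each other. Now apply induction on $m$.
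\end{proof}

\begin{corollary}[Transverse arcs make progress]\label{corollary:progress}
Under the same girth hypothesis, let $\tau_0,\dots,\tau_s\in\tilde K_m$ be joined consecutively by transverse $j$-arcs of length at most $r$. Suppose that at each intermediate $\tau_i$ the end facets of the two arcs are not $r$-close. Then at least $s$ walls separate $\tau_0$ from $\tau_s$.
\end{corollary}
\begin{proof}
Choose a half-space $\h_i$ containing $\tau_i$ and disjoint from $\tau_{i-1}$. By Lemma~\ref{lemma:separation} at $\tau_i$, the complement of $\h_i$ is disjoint from $\h_{i+1}$. So the $\h_i$ are strictly decreasing.
\end{proof}

\section{Generic covers}\label{section:covers}

In this section we choose $G_m$ so that small subsets of $K_{m+1}$ can be cut cheaply into bounded pieces.

\subsection{Sparse graphs}

\begin{lemma}[Cutting]\label{lemma:cutting}
Let $U$ be a finite graph of girth greater than $2D+4$. Suppose that every subgraph with $v$ vertices has at most $(1+\epsilon)v$ edges, where $\epsilon\le 1/(6D+12)$. Then there is a random set of edges, containing each edge with probability at most $1/D$, whose removal leaves components of diameter at most $4D$.
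\end{lemma}
\begin{proof}
Call a path of $2D+3$ edges whose interior vertices have degree $2$ a \emph{thread}. A nonempty subgraph of minimum degree at least $2$ contains a thread. Indeed, either one of its components is a cycle, or its edges, of which there are at least $v$, form at most $3\epsilon v$ maximal unbranched paths. So $U$ can be built by successively adding isolated vertices, pendant vertices and threads.

Omit the middle edge of each thread. What remains is a forest, rooted at the vertices that were added as isolated vertices. Choose a residue modulo $D$ at random, and remove the forest edges whose endpoint nearer the root has depth in this residue class. The pieces of the forest have height less than $D$. A piece containing an endpoint of an omitted edge has its highest vertex inside the corresponding half-thread. So each piece contains at most one such endpoint, and restoring the omitted edges only joins pieces in pairs.
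\end{proof}

\subsection{Random partitions}

\begin{theorem}[Generic Cover]\label{theorem:cover}
Given $K_m$ and $D_*\ge k$, there are $\eta,B>0$ such that for all sufficiently large $N_1,\dots,N_k$ we can choose $K_{m+1}$ with girth greater than $10kD_*$ and the following property.

For each $1\le i\le k$, the vertices of $K_{m+1}$ are partitioned into \emph{fibers of stage $i$}, of size at most $BN_1\cdots N_i$. Call a set of vertices \emph{light} if for every $i$ it meets each fiber of stage $i$ in at most $\eta N_i$ points. Then for $k\le D\le D_*$, every light set has a random partition such that:
\begin{enumerate}
\item two points at distance $r\le D$ are separated with probability at most $r/D$;
\item three points of one face lie in three different parts with probability at most $k^2/D^2$; and
\item if $x_0,x_1,\dots$ are vertices of $\Sigma_m$ with consecutive distances at most $D$, whose images lie in one part, then $d(x_0,x_t)\le 4kD$ for all $t$.
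\end{enumerate}
\end{theorem}
\begin{proof}
Wall stabilizers are retracts of the residually finite group $W_m$, so they are separable. Hence the kernel of the color count has a finite index subgroup $G^0$ whose nontrivial elements move all vertices more than $10kD_*$, and which never takes a wall to a different wall within distance $10kD_*$.

The walls of color $i$ are dual to a tree, which is a point if the color is unused. The group $G^0$ acts on this tree without inversions. Let $\Omega_i^0$ be the quotient graph, and fix a finite cover $\Omega_i$ of it with girth greater than $10kD_*$.

Let $\Omega_i'$ be a uniformly random $N_i$-fold cover of $\Omega_i$, and put $\epsilon=1/(6D_*+12)$. For $v\le N_i/2$, the expected number of $v$-element sets spanning more than $(1+\epsilon)v$ edges is at most
$$(B_1N_i/v)^v\,(2v/N_i)^{(1+\epsilon)v},$$
where $B_1$ depends only on $\Omega_i$. For small enough $\eta_0$, the sum over $v\le\eta_0N_i$ tends to $0$ as $N_i\to\infty$. So we may fix $\Omega_i'$ in which every subgraph with at most $\eta_0N_i$ vertices satisfies the hypotheses of Lemma~\ref{lemma:cutting}.

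Pull the $\Omega_i'$ back to covers of $G^0\backslash\Sigma_m$, and let $G_m\backslash\Sigma_m$ be a component of their fiber product. It has maps $p_i$ to $\Omega_i'$. A fiber of stage $i$ is a set of vertices with given values of $p_{i+1},\dots,p_k$. The bound on its size is clear. Let $B_0$ bound the sizes of balls of radius $4D_*$ in the $\Omega_i'$. This bound is independent of the $N_i$. Put $\eta=\eta_0B_0^{-k}$.

We refine a light set in the stages $i=k,k-1,\dots,1$. At the start of stage $i$, each part $A$ lies in at most $B_0^{k-i}$ fibers of stage $i$. So the $D$-neighborhood $U$ of $p_i(A)$ has at most $\eta_0N_i$ vertices. Cut $U$ by Lemma~\ref{lemma:cutting}, with fresh randomness, and split $A$ according to the component containing $p_i(x)$. On each new part $p_i$ takes at most $B_0$ values, so the induction continues.

A geodesic of length $r$ projects to paths in the $\Omega_i'$ whose lengths sum to $r$. This gives (1). A face projects to a vertex or an edge of each $\Omega_i'$. So separating three of its points requires cutting a specified edge at each of two different stages. This gives (2).

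For (3), consider the first $t$ with $d(x_0,x_t)>4kD$. A geodesic from $x_0$ to $x_t$ has length at most $5kD$, and crosses more than $4D$ walls of some color $i$. These walls give distinct edges of $\Omega_i^0$. So the geodesic projects to a reduced path in $\Omega_i'$, which is a geodesic by the girth bound. But the image of a part under $p_i$ has diameter at most $4D$.
\end{proof}

\subsection{Rounding chains}

For a chain $a$ with coefficients in an abelian group, write $|a|$ for the number of simplices in its support.

\begin{lemma}[Rounding]\label{lemma:rounding}
There are integers $D_0,C_1$ depending only on $n$ as follows. Let $K_{m+1}$ be as in Theorem~\ref{theorem:cover}, with $D_*\ge D_0$. Let $a$ be a $2$-chain in $|K_{m+1}|$, with any coefficients, such that the union of the faces occurring in $a$ is light. Then there is a $3$-chain $b$ with
$$|b|\le C_1|a|,\qquad |a-\partial b|\le \tfrac14|a|+C_1|\partial a|.$$
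\end{lemma}
\begin{proof}
Take the random partition with parameter $D=D_0$, to be chosen below. Split each part into \emph{pieces}, namely the classes of the equivalence relation generated by lying in a common face. By (3) and the girth bound, each piece lifts to $\Sigma_m$ with diameter at most $8kD$. Choose a base point in each piece, and a vertex of each face $F$ occurring in $a$. For a lift $\tilde F$, let $p(\tilde F)$ be the base point of the lifted piece containing its chosen vertex.

Let $Y$ be the preimage in $|\tilde K_{m+1}|$ of the complex generated by the support of $a$. Then $p$ is an equivariant simplicial map from $Y$ to the full simplex on the set $W_m$. The group $G_m$ acts freely on the finite nonempty subsets of $W_m$. So by acyclic carriers there is an equivariant chain map from the oriented chains of this full simplex to those of $|\tilde K_{m+1}|$, which sends a simplex $Z$ into $\Car(Z)$. Let $\psi$ be its composite with $p$.

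Again by acyclic carriers, there is an equivariant chain homotopy $P$ between the inclusion and $\psi$. It sends $\sigma$ into $\Car(F\cup p(\sigma))$, where $F$ is the largest face of $\sigma$. Both maps descend to $|K_{m+1}|$, and by Lemma~\ref{lemma:carrier} we have $|\psi\sigma|,|P\sigma|\le CD$.

For a $2$-simplex $\sigma$ we have $\psi\sigma=0$, unless the three chosen vertices lie in different parts. By (2), the expected value of $|\psi a|$ is at most $(k^2/D^2)\cdot CD|a|$. Choose $D_0$ so that this is at most $|a|/4$, and fix a partition achieving this bound. Since $a-\partial Pa=\psi a+P\partial a$, we may take $b=Pa$.
\end{proof}

\section{Cycles force dense graphs}\label{section:cycles}

\subsection{Test graphs}

\begin{definition}
A \emph{test graph} with constants $\ell\ge 1$ and $\Delta\ge 2$ is a finite graph $\Gamma$ of maximum degree at most $\Delta$, with a map to $G\backslash\Sigma$ taking vertices to vertices, such that the following holds. Every reduced path of $s$ edges lifts to a path in $\Sigma$ whose endpoints are at distance between $s$ and $\ell s$. For $H\le G$, write $\Gamma_H$ for the pullback of $\Gamma$ to $H\backslash\Sigma$.
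\end{definition}

\begin{theorem}[Dense Subgraph]\label{theorem:dense}
For every $c\in(0,1)$ the tower can be chosen so that there is a finite family of test graphs with the following property. If $H\le G$ and $H_3(H;M)\ne 0$ for some module $M$, then for some $\Gamma$ in the family, $\Gamma_H$ has a finite nonempty subgraph in which every degree exceeds $1+\Delta^{1-c/\ell}$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The order of the choices}\label{subsection:order}

A number $\alpha_3>0$ depending only on $n$ is specified in \S~\ref{subsection:heavy}. We proceed in steps $j=3,\dots,n$. At the start of step $j$ we know $K_1,\dots,K_{j-2}$ and $\alpha_j$. A positive quantity determined by $n$ and the choices made so far is a \emph{$j$-constant}.

In step $j$ we first choose $j$-constants $R_j$ and $\alpha_{j+1}\le\alpha_j/2$, as required in \S~\ref{subsection:pushing} and \S~\ref{subsection:transverse}. Put $r_j=2R_j+1$. We then construct $K_{j-1}$ by Theorem~\ref{theorem:cover}, with
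$$D_*=D_0+2k\max_{j'\le j}(r_{j'}+1).$$
The resulting $\eta$ and $B$ are $j$-constants. The numbers $N_1,\dots,N_k$ for this cover are chosen last, in this order, each very large compared with the $j$-constants and with its predecessors. After step $n$, construct $K_n$ using the last value of $D_*$. All girths are then large enough for Corollary~\ref{corollary:progress} to apply to $j$-arcs of length at most $r_j$.

Fix a level $j$ and a stage $i$. A \emph{marked arc} is a $j$-arc of length at most $r_j$, together with a choice, at each end facet $f$, of a fiber of stage $i$ in $K_{j-1}$ meeting $\phi_j(f)$. We identify a marked arc with its reverse.

A face of level less than $j$ lies in at most $\#K_{j-2}$ facets, and so does a vertex of $K_{j-1}$. So there is a $j$-constant $b$ with two properties. At most $b$ marked arcs end at any facet. Also, for any marked arc, at most $b$ others have an end at the same face as one of its ends, with $r_j$-close end facets. Divide the marked arcs of $K_n$ into $b+1$ \emph{classes} so that two arcs related in this way are never in the same class. Marked arcs in covers inherit their classes.

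For each level, stage and class, define a graph $\Gamma$. Its vertices are the pairs $(\tau,\Phi)$, where $\tau\in K_n$ has level $j$ and $\Phi$ is a fiber of stage $i$ in $K_{j-1}$. Its edges are the transverse marked arcs in the class. Map $(\tau,\Phi)$ to a vertex of $\tau$, and each edge to a path through its facets. By Corollary~\ref{corollary:progress} this is a test graph, with
\begin{equation}\label{equation:test}
\ell=k(r_j+1),\qquad \Delta=B'N_1\cdots N_i,
\end{equation}
where $B'$ is a $j$-constant. These graphs form our family.

\subsection{Heavy facets}\label{subsection:heavy}

Let $X_H$ be the cover of $X$ corresponding to $H$. The \emph{level} of a simplex is the level of its smallest face. Give a simplex of level $j$ the weight $\Lambda^j$, where $\Lambda=4C_1$.

Let $z$ be a $3$-cycle of $X_H$, with local coefficients in $M$, representing a nonzero class. Choose it so that its support has least total weight in that class. The simplices of the support are called \emph{cells}. Let $S=|z|$, and let $s_j$ be the number of cells of level $j$. Every cell has level at least $3$. For each cell $\sigma$, choose a facet $f(\sigma)$ containing its largest face. A given facet is chosen at most $C$ times.

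For a face $\tau$ of level $j\ge 3$, let $A_\tau$ be the union of the sets $\phi_j(f(\sigma))$ over the cells with $f(\sigma)\supset\tau$. A fiber $\Phi$ of stage $i$ in $K_{j-1}$ is \emph{heavy at $\tau$} if $|\Phi\cap A_\tau|>\eta N_i$. Since $\sum_\tau|A_\tau|\le CS$, we have
\begin{equation}\label{equation:few}
\#\{(\tau,\Phi):\text{$\tau$ has level $j$, and $\Phi$ has stage $i$ and is heavy at $\tau$}\}\le \frac{CS}{\eta N_i}.
\end{equation}
A chosen facet $f$ is \emph{$j$-heavy} if $\phi_j(f)$ meets a fiber which is heavy at some $\tau\subset f$ of level $j$. Let $h_j$ count the cells for which $f(\sigma)$ is $j$-heavy. For each $\tau$, the chosen facets which contain $\tau$ and are not $j$-heavy have light union in the link of $\tau$.

\begin{lemma}[Cells are heavy]\label{lemma:heavy}
We have $s_j\le C(h_j+s_{>j})$, where $s_{>j}=\sum_{j'>j}s_{j'}$.
\end{lemma}
\begin{proof}
The part of $z$ whose cells have smallest face $\tau$ is a cone $\tau*a_\tau$, where $a_\tau$ is a $2$-chain in the link $|K_{j-1}|$. Since $z$ is a cycle, each simplex of $\tau*\partial a_\tau$ is obtained by deleting the smallest face of a cell of higher level. So $\sum|\partial a_\tau|\le s_{>j}$, the sum being over the faces of level $j$.

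Let $a'_\tau$ be the part of $a_\tau$ coming from cells whose chosen facet is not $j$-heavy. Then
$$\sum|a'_\tau|\ge s_j-h_j,\qquad \sum|\partial a'_\tau|\le s_{>j}+3h_j.$$
Let $b_\tau$ be given by Lemma~\ref{lemma:rounding} applied to $a'_\tau$. Adding $\partial(\tau*b_\tau)$ to $z$ replaces $\tau*a'_\tau$ by $\tau*(a'_\tau-\partial b_\tau)$, and adds $b_\tau$, whose simplices have level less than $j$. Do this for every $\tau$. The weight changes by at most
$$\Lambda^j\sum\left(-\tfrac34|a'_\tau|+C_1|\partial a'_\tau|\right)+\Lambda^{j-1}C_1\sum|a'_\tau|.$$
This is nonnegative by minimality, so $\sum|a'_\tau|\le 2C_1\sum|\partial a'_\tau|$.
\end{proof}

By downward induction there is $C_2$, depending only on $n$, such that
$$\sum_{j'\ge j}s_{j'}\le C_2\sum_{j'\ge j}h_{j'}$$
for all $j$. Put $\alpha_3=1/(2C_2)$. Then $h_j\ge\alpha_jS$ for some $j$. \emph{From now on $j$ is the largest such level.} Thus
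\begin{equation}\label{equation:negligible}
\sum_{j'>j}h_{j'}\le 2\alpha_{j+1}S,\qquad s_{>j}\le 2C_2\alpha_{j+1}S.
\end{equation}
Fix a stage $i$ responsible for at least $h_j/k$ of the $j$-heavy cells. Those among them of level at most $j$ are called \emph{sources}. If $\alpha_{j+1}$ is small, there are at least $\alpha_jS/(2k)$ sources. For each source choose a witness $(\tau,\Phi)$ of stage $i$ to its heaviness.

\subsection{Pushing toward the sources}\label{subsection:pushing}

\begin{lemma}[Many arcs]\label{lemma:many}
For suitable $R_j$ there is a $j$-constant $\beta$ such that, if $\alpha_{j+1}$ is small enough, the following holds. There are at least $\beta S$ marked arcs in $X_H$ whose end facets are chosen facets of sources, and whose end faces and fibers are witnesses for these sources.
\end{lemma}
\begin{proof}
Call two cells of level at most $j$ \emph{adjacent} if they share a $2$-simplex. The largest face of that $2$-simplex has level at most $j-2$. This has two consequences. A $2$-simplex lies in at most $b_1$ cells of level at most $j$, for a $j$-constant $b_1$. And the chosen facets along a path of adjacent cells form a $j$-path.

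Write $R=R_j$, and let $U_t$ be the set of cells at most $t$ steps from a source. For each cell of $U_R$, fix a shortest path to a source. Lifting this path assigns to each lift $\tilde\sigma$ a lift $\tilde\tau(\tilde\sigma)$ of the witness face of the source, and this assignment is $H$-equivariant.

For each face $\tilde\tau$ of level $j$, acyclic carriers give a chain homotopy $P_{\tilde\tau}$ from the identity of $|\tilde K_n|$ to the constant map at $\tilde\tau$. It sends a simplex with largest face $F$ into $\Car(\tilde\tau\cup F)$. We choose these homotopies equivariantly in $\tilde\tau$. For $t<R$, let $z_\sigma$ be the term of $z$ on the cell $\sigma$. Then
$$z'=z-\partial\sum_{\sigma\in U_t}P_{\tilde\tau(\tilde\sigma)}z_\sigma
=z-\sum_{\sigma\in U_t}z_\sigma+\sum_{\sigma\in U_t}P_{\tilde\tau(\tilde\sigma)}\partial z_\sigma$$
is homologous to $z$.

Call a $2$-simplex a \emph{conflict} if a lift of it lies in lifts of two cells of $U_t$ with different values of $\tilde\tau$. Since $\partial z=0$, the terms of the last sum cancel, except on conflicts and on $2$-simplices which also lie in a cell outside $U_t$. By Lemma~\ref{lemma:carrier}, each exception contributes weight at most $Cb_1(t+2)$. If there are $Q$ conflicts, minimality gives
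$$\frac{\alpha_jS}{2k}\le|U_t|\le Cb_1(t+2)\bigl(4|U_{t+1}\setminus U_t|+4s_{>j}+Q\bigr).$$

For some $t<R$ we have
$$(t+2)\,|U_{t+1}\setminus U_t|\le S\Big/\sum_{u<R}\frac1{u+2}.$$
The harmonic series diverges, so we can choose $R$ to make the first term on the right of the minimality inequality at most $\alpha_jS/(8k)$. By \eqref{equation:negligible}, a small enough $\alpha_{j+1}$ does the same for the second term. Hence $Q/S$ is bounded below by a $j$-constant.

Each conflict gives a path of at most $2R+1$ steps between two sources, whose lifted witness faces are distinct. So it gives a marked arc. A marked arc determines each cell of the path up to $C$ choices, so it arises from at most $C^{2R+2}$ conflicts, after enlarging $C$.
\end{proof}

\subsection{Most arcs are transverse}\label{subsection:transverse}

Discard the arcs of Lemma~\ref{lemma:many} which have an end facet that is $j'$-heavy for some $j'>j$. By \eqref{equation:negligible} there are at most $2b\alpha_{j+1}S$ of these, and we require this to be at most $\beta S/2$. So some class contains a set $\mathcal A$ of at least $\beta S/(2b+2)$ surviving arcs. Let $\mathcal V$ be the set of pairs counted in \eqref{equation:few}.

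\begin{lemma}[Few arcs are not transverse]\label{lemma:transverse}
At most $C|\mathcal V|$ arcs of $\mathcal A$ are not transverse.
\end{lemma}
\begin{proof}
If an arc is not transverse, its end faces meet in a face $\omega$ of some level $j'>j$. Fix $\omega$. Let $\mathcal A_\omega$ be the graph whose edges are the arcs with this intersection, and whose vertices are their end faces.

The map $\phi_{j'}$ takes these arcs to transverse $j$-arcs in $K_{j'-1}$, and does not affect closeness. The arcs all belong to one class. So by Corollary~\ref{corollary:progress}, no cycle of $\mathcal A_\omega$ lifts to a closed path in $\tilde K_{j'-1}$.

For each vertex $\tau$ of $\mathcal A_\omega$, choose a vertex of $\phi_{j'}(\tau)$. These points form a light set, because the end facets are not $j'$-heavy. The points at the two ends of an arc are at distance at most $k(r_j+1)$. Apply Theorem~\ref{theorem:cover} with $D=2k(r_j+1)$. By (1), there is a partition for which at least half of the edges of $\mathcal A_\omega$ have both ends in one part. By (3) and the girth bound, any cycle of such edges would lift to a closed path. So these edges form a forest.

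Therefore $\mathcal A_\omega$ has at most twice as many edges as vertices. Now sum over $\omega$, noting that each $\tau$ has at most $2^k$ subfaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:dense}]
The transverse arcs of $\mathcal A$ are edges of $\Gamma_H$ for a single test graph $\Gamma$, and their endpoints lie in $\mathcal V$. By \eqref{equation:few} and Lemma~\ref{lemma:transverse}, their number is at least
$$\left(\frac{\beta\eta N_i}{C(2b+2)}-C\right)|\mathcal V|.$$
For large $N_i$ this is at least $\theta N_i|\mathcal V|$, where $\theta$ is a $j$-constant. Repeatedly deleting vertices of degree less than $\theta N_i$ therefore leaves a nonempty subgraph. By \eqref{equation:test}, it remains to require that
$$\theta N_i>1+(B'N_1\cdots N_i)^{1-c/\ell}.$$
This holds when $N_i$ is large compared with the $j$-constants and $N_1,\dots,N_{i-1}$, as \S~\ref{subsection:order} permits.
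\end{proof}

\section{Random quotients}\label{section:quotient}

\begin{theorem}[Sparse Quotient]\label{theorem:quotient}
There is $c\in(0,1)$, depending only on $k$, as follows. For any choice of the tower and any finite family of test graphs, $G$ has a hyperbolic quotient $\bar G$ such that:
\begin{enumerate}
\item a $K(\bar G,1)$ is obtained from $G\backslash\Sigma$ by attaching finitely many cones on spaces homotopy equivalent to finite graphs; and
\item if $H$ is the preimage of a subgroup of infinite index in $\bar G$, then for each test graph, every finite nonempty subgraph of $\Gamma_H$ has a vertex of degree at most $1+\Delta^{1-c/\ell}$.
\end{enumerate}
\end{theorem}

Put $\lambda=\min(\lambda_0,1)/40$ and $\epsilon=\lambda/100$. We shall take $c=\epsilon/8$. Notation from earlier proofs is reused in this section.

\subsection{Bundles of paths}\label{subsection:bundles}

Fix a test graph $\Gamma$, and choose a lift to $\Sigma$ of the image of each vertex. Each path $\pi$ in $\Gamma$ then determines an element $g(\pi)\in G$. This assignment is multiplicative, and is injective on the reduced paths between two given vertices. Let $\rho$ be the representation of $G$ on $\ell^2(H\backslash G)$.

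Choose a large integer $m$, depending on $\Gamma$, and put $a=\lceil\epsilon m/\ell\rceil$. We will arrange that for all vertices $v,v'$,
\begin{equation}\label{equation:norm}
\Bigl\|\sum_\pi\rho(g(\pi))\Bigr\|\le C\Delta^{m-a/4},
\end{equation}
where the sum is over the reduced paths of length $m$ from $v$ to $v'$. Here and below $C$ is an absolute constant.

This implies (2). A finite subgraph of $\Gamma_H$ with minimum degree $\delta+1$ contains at least $\delta^m$ reduced paths of length $m$ from each vertex. So \eqref{equation:norm} gives $\delta^m\le C|V(\Gamma)|^2\Delta^{m-a/4}$. For large $m$ it follows that $\delta\le\Delta^{1-c/\ell}$.

Sort the reduced paths of length $m$ from $v$ to $v'$ into \emph{bundles}, according to their first $a$ edges and last $a$ edges. There are at most $\Delta^a$ prefixes and $\Delta^a$ suffixes, and each bundle has at most $\Delta^{m-2a}$ paths. Discard the bundles with fewer than $\Delta^{m-3a}$ paths. This loses at most $\Delta^{m-a}$ paths.

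Choose a prime $p\equiv 1\pmod 4$ so that $D=p+1$ lies between $\Delta^{a/2}$ and $2\Delta^{a/2}$. A \emph{system} is a list $E_1,\dots,E_D$ of remaining bundles with distinct prefixes and distinct suffixes. Remove systems one at a time for as long as possible. The bundles left over all use one of fewer than $D$ prefixes or one of fewer than $D$ suffixes. So they contain at most $4\Delta^{m-a/2}$ paths.

Let $A_i$ be the mean of $\rho(g(\pi))$ over $\pi\in E_i$. There are at most $\Delta^{2a}/D$ systems, and all these operators have nonnegative matrix entries. So \eqref{equation:norm} will follow if each of the removed systems satisfies
\begin{equation}\label{equation:system}
\|A_1+\cdots+A_D\|\le C\sqrt D.
\end{equation}

\subsection{The relators}

We now have finitely many systems, coming from all the test graphs. We fix them and let a new parameter $T$ tend to infinity. The notation $O(1)$ means bounded independently of $T$ and of the random choices below.

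For each system, take a bipartite $D$-regular Ramanujan graph $\Theta$ of Lubotzky--Phillips--Sarnak \cite{LPS}. These graphs have $q(q^2-1)$ vertices and girth at least $4\log_pq-\log_p4$, for primes $q\equiv 1\pmod 4$ with $(p/q)=-1$. Their nontrivial eigenvalues have modulus at most $2\sqrt p$. So we may assume that $\Theta$ has girth at least $T/m$, and at most $8D^{T/m}$ vertices.

Properly color the edges of $\Theta$ by $1,\dots,D$, and orient them from left to right. Label each edge of color $i$ by an independent uniformly random element of $E_i$. This defines a map from $\Theta$ to $\Gamma$.

Fix a finite generating set of $G$. For each system and each generator $x$, take also a path $I$ of $2\lceil T/m\rceil$ edges, starting at a left vertex. Color its edges alternately $1$ and $2$, and label them randomly in the same way. Let $\bar G$ be the quotient of $G$ by all the subgroups $\pi_1(\Theta)$ and all the elements $x\,g(I)$.

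Consecutive labels along a reduced path cancel in fewer than $a$ edges, and the amount of cancellation is determined by the colors. So a reduced path $\gamma$ of $s$ edges in $\Theta$ or $I$ lifts to a path whose endpoints are at distance between $sm/2$ and $s\ell m$. Moreover, $g(\gamma)$ determines all the labels on $\gamma$. Put $h=(\log\Delta)/\ell$. If $\gamma$ is embedded, it follows that
\begin{equation}\label{equation:probability}
\Pr\bigl(g(\gamma)=g\bigr)\le\Delta^{-(m-3a)s}\le e^{-hL/2}
\end{equation}
for every $g$ corresponding to a distance of at least $L$ between the endpoints. Also $D^{T/m}\le e^{\epsilon hT}$, since $m$ is large.

Call the lifts to $\Sigma$ of the trees $\tilde\Theta$ and the paths $I$ \emph{sheets}. They are indexed by $G/\pi_1(\Theta)$ and by $G$ respectively, and are quasi-isometrically embedded with constants $O(1)$.

\begin{lemma}[Short overlaps]\label{lemma:overlaps}
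Fix $\kappa$. With probability tending to $1$, the $\kappa$-neighborhoods of any two distinct sheets meet in a set of diameter at most $\lambda T$.
\end{lemma}
\begin{proof}
Otherwise two distinct sheets contain reduced paths $\gamma,\gamma'$ which stay $O(1)$ apart, and whose endpoints are at distance $\lambda T+O(1)$. Name them so that $\gamma$ has the larger value of $h$. Each has at most a tenth as many edges as the relevant girth bound $T/m$.

Cut $\gamma$ into $\gamma_1,\dots,\gamma_9$, each spanning distance $\lambda T/9+O(1)$, and cut $\gamma'$ correspondingly. For large $T$ there are at most $e^{3\epsilon hT}$ possibilities for the images of these subdivided paths in the graphs. Fix one.

We claim that for some $i$, the labels on the edges outside $\gamma_i$ confine $g(\gamma_i)$ to a set of size polynomial in $T$. Given the claim, \eqref{equation:probability} bounds the probability by a polynomial times $e^{-\lambda hT/20}$. Since $3\epsilon<\lambda/20$, the lemma follows.

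If the images of some $\gamma_i$ and $\gamma_i'$ have no edge in common, the claim is clear, because $g(\gamma_i')$ determines $g(\gamma_i)$ up to $O(1)$ choices. So suppose that they share an edge for every $i$. The images of $\gamma$ and $\gamma'$ have connected intersection, by the girth bound. So a single element $u\in G$ carries the shared edges of $\gamma$ to the corresponding edges of $\gamma'$. It is nontrivial, since the sheets are distinct.

The element $u$ moves a vertex of $\gamma_1$ to within $O(1)$ of $\gamma_1$, and likewise for $\gamma_9$. These two vertices are displaced by at most $\lambda T/9+O(1)$. Since $G$ is torsion-free and hyperbolic, they lie within $\lambda T/9+O(1)$ of an axis of $u$. Hence $\gamma_5$ lies within $O(1)$ of this axis.

Translate so that $\gamma$ starts at a fixed lift. The labels on $\gamma_1$ determine $u$ up to polynomially many choices. The labels on $\gamma_1,\dots,\gamma_4$ determine the start of $\gamma_5$. Given these, there are $O(T)$ choices for its end. This proves the claim with $i=5$.
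\end{proof}

We can now verify part (1) of Theorem~\ref{theorem:quotient}. The translates of $I$ by the powers of $x\,g(I)$ form a chain of distinct sheets, each spanning distance at least $T$, with consecutive ends $O(1)$ apart. By Lemma~\ref{lemma:overlaps}, an axis of $x\,g(I)$ follows these sheets, apart from at most $\lambda T+O(1)$ at each end of each sheet. So $x\,g(I)$ has translation length at least $T/2$. So does every nontrivial element of $\pi_1(\Theta)$.

Let the $Y_i$ be the convex hulls of these axes and of the trees $\tilde\Theta$. They lie within $O(1)$ of those sets (\cite{Haglund}, Thm.~H). An overlap of length $10\lambda T$ between two of their translates contains an overlap longer than $\lambda T$ between single sheets. Those sheets must coincide, and then so do the translates. Thus Theorem~\ref{theorem:Coulon} applies, with $T/2$ in place of $T$. The groups $R_i$ are finitely generated and free, so each $R_i\backslash Y_i$ is homotopy equivalent to a finite graph.

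\subsection{The spectral gap}

It remains to prove \eqref{equation:system}. Consider a sequence of two or four colors in which consecutive colors differ. It determines a reduced path from each left vertex of $\Theta$, and each edge lies in $O(1)$ of these paths. By the law of large numbers, we may assume that every possible sequence of labels occurs along them with frequency within a factor $1\pm1/D$ of its probability. Fix a labeling with this property for which the conclusion of Lemma~\ref{lemma:overlaps} holds. Nothing in this choice depends on $H$.

Let $H$ be as in the theorem, so that $\rho$ factors through $\bar G$ and has no nonzero invariant vector. Let $Q$ be the mean of $A_{i_1}A_{i_2}^*$ over $i_1\ne i_2$. Let $Q_4$ be the mean of $A_{i_1}A_{i_2}^*A_{i_3}A_{i_4}^*$ over sequences with consecutive indices distinct. Both operators are self-adjoint.

Fix a vector $\xi$. For a left vertex $y$ put $F(y)=\rho(g_y)\xi$, where $g_y\in\bar G$ is the label of any path to $y$ from a left base vertex. This is well defined because $\pi_1(\Theta)$ dies in $\bar G$. For any path $\gamma$ between left vertices $y$ and $y'$,
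$$\tfrac12\|F(y)-F(y')\|^2=\textnormal{Re}\,\langle(1-\rho(g(\gamma)))\xi,\xi\rangle.$$

Let $P$ be the two-step random walk on the left vertices. Its spectrum lies in $[0,4/D]\cup\{1\}$, so $1-P^2\le(1+4/D)(1-P)$. Use the uniform probability measure on the left vertices. Averaging the nonnegative quantities above gives
\begin{align*}
\langle(1-P)F,F\rangle&\le(1+1/D)\,\langle(1-Q)\xi,\xi\rangle,\\
\langle(1-P^2)F,F\rangle&\ge(1-1/D)^4\,\langle(1-Q_4)\xi,\xi\rangle.
\end{align*}
Hence $1-Q_4\le(1+C/D)(1-Q)$.

Next, $Q^2=(1-1/D)Q_4+Q'/D$, where $Q'$ is the mean of the terms with $i_2=i_3$. The inequality
$$\|\xi-\rho(gg')\xi\|^2\le 2\|\xi-\rho(g)\xi\|^2+2\|\xi-\rho(g')\xi\|^2$$
gives $1-Q'\le 4(1-Q)$. Altogether,
$$1-Q^2\le(1+C/D)(1-Q).$$
So the spectrum of $Q$ lies in $[-1,C/D]\cup\{1\}$.

If $1$ were in the spectrum, it would be isolated, and hence an eigenvalue. An eigenvector would be fixed by every $g(\pi)g(\pi')^{-1}$ with $\pi\in E_1$ and $\pi'\in E_2$. These elements generate $\bar G$, because of the relators $x\,g(I)$. This is impossible, so $Q\le C/D$. Finally,
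$$\Bigl(\sum A_i\Bigr)\Bigl(\sum A_i\Bigr)^*=D(D-1)Q+\sum A_iA_i^*\le(C+1)D.$$
This proves \eqref{equation:system}, and completes the proof of Theorem~\ref{theorem:quotient}.

\subsection{The dimension gap}

\begin{theorem}[Dimension Gap]\label{theorem:main}
For every $n\ge 3$ there is a torsion-free hyperbolic group of homological and cohomological dimension $n$ in which every subgroup of infinite index has homological dimension at most $2$.
\end{theorem}
\begin{proof}
The constant $c$ of Theorem~\ref{theorem:quotient} depends only on $k$, and so only on $n$. Use it in Theorem~\ref{theorem:dense} to choose the tower and the test graphs. Then let $\bar G$ be given by Theorem~\ref{theorem:quotient}.

Up to homotopy, a $K(\bar G,1)$ is obtained from $X$ by attaching finitely many $2$-cells. So $\bar G$ is torsion-free and has dimension at most $n$. Since $n\ge 3$, the class in \eqref{equation:top} survives, and both dimensions equal $n$.

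Let $\bar H\le\bar G$ have infinite index, let $H$ be its preimage in $G$, and let $M$ be an $\bar H$-module. By part (2) of Theorem~\ref{theorem:quotient}, no $\Gamma_H$ has a subgraph of the kind produced by Theorem~\ref{theorem:dense}. Hence $H_3(H;M)=0$. A $K(\bar H,1)$ is obtained from $X_H$ by attaching $2$-cells, so $H_3(H;M)$ surjects onto $H_3(\bar H;M)$. Thus $H_3(\bar H;M)=0$ for every $M$, and $\bar H$ has homological dimension at most $2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Amit_Linial} A. Amit and N. Linial, \emph{Random lifts of graphs: edge expansion}, Combin. Probab. Comput. 15 (2006).
\bibitem{Bestvina} M. Bestvina, \emph{Questions in geometric group theory}, problem list, updated July 2004.
\bibitem{Bieri} R. Bieri, \emph{Homological dimension of discrete groups}, 2nd ed., Queen Mary College Mathematics Notes, 1981.
\bibitem{CFM} C. Connell, B. Farb and D. B. McReynolds, \emph{A vanishing theorem for the homology of discrete subgroups of $\mathrm{Sp}(n,1)$ and $\mathrm{F}_4^{-20}$}, arXiv:1506.03516.
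\bibitem{Corlette} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).
\bibitem{Coulon} R. Coulon, \emph{Asphericity and small cancellation theory for rotation families of groups}, Groups Geom. Dyn. 5 (2011); arXiv:0907.4577.
\bibitem{Danzer} L. Danzer, \emph{Regular incidence-complexes and dimensionally unbounded sequences of such, I}, Ann. Discrete Math. 20 (1984).
\bibitem{Davis} M. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem{Delzant_Gromov} T. Delzant and M. Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. 1 (2008).
\bibitem{Federer_Fleming} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem{FFS} F. Fournier-Facio and B. Sun, \emph{Dimensions of finitely generated simple groups and their subgroups}, arXiv:2503.01987.
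\bibitem{Gromov} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).
\bibitem{Haglund} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).
\bibitem{JS} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. 78 (2003).
\bibitem{KPR} P. Klein, S. Plotkin and S. Rao, \emph{Excluded minors, network decomposition, and multicommodity flow}, Proc. 25th ACM STOC (1993).
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).
\bibitem{Osajda} D. Osajda, \emph{A construction of hyperbolic Coxeter groups}, Comment. Math. Helv. 88 (2013).
\bibitem{Silberman} L. Silberman, \emph{Addendum to ``Random walk in random groups'' by M. Gromov}, Geom. Funct. Anal. 13 (2003).
\bibitem{Wilton} H. Wilton, \emph{Surface groups among cubulated hyperbolic and one-relator groups}, arXiv:2406.02121.
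\end{thebibliography}

\end{document}
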